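\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\ca}{\curvearrowright}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\calc}{\mathcal C}
\newcommand{\bY}{\mathbf Y}
\newcommand{\gate}{\mathfrak g}

\begin{document}

\title[Weak amenability and $W^*$-superrigidity]{Weak Amenability and $W^*$-Superrigidity for Mapping Class Groups and Torelli Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

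\begin{abstract}
We prove that the mapping class group of every compact orientable surface is weakly amenable. It follows that an infinite subgroup of a mapping class group is Cartan-rigid if and only if its FC-center is finite.

Combining this with known orbit equivalence rigidity theorems, we show that every free, ergodic, probability measure preserving action of the mapping class group of a non-exceptional surface is stably $W^*$-superrigid. The same holds for the Torelli group and the Johnson kernel in every genus at least three, as conjectured by Chifan and Kida.
\end{abstract}

\maketitle

\section{Introduction}

A free, ergodic, probability measure preserving (p.m.p.) action $\Gamma\ca X$ of an infinite countable group determines two coarser objects, its orbit equivalence relation and the II$_1$ factor $L^\infty(X)\rtimes\Gamma$. Rigidity theory asks when they remember the action. Two actions are \emph{stably conjugate} if they are induced from actions of finite index subgroups which become conjugate after dividing by finite normal subgroups. The action $\Gamma\ca X$ is \emph{stably $OE$-superrigid} if every free, ergodic, p.m.p.\ action $\Lambda\ca Y$ that is stably orbit equivalent to it is stably conjugate to it. It is \emph{stably $W^*$-superrigid} if the same conclusion follows from the weaker assumption that $L^\infty(X)\rtimes\Gamma$ is isomorphic to an amplification of $L^\infty(Y)\rtimes\Lambda$.

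By Singer's theorem \cite{Si55}, the first property implies the second when $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. The group $\Gamma$ is called \emph{$\calc$-rigid} if this uniqueness holds for all of its free, ergodic, p.m.p.\ actions. Building on work of Ozawa and Popa \cite{OP10a}, Popa and Vaes proved that non-elementary hyperbolic groups are $\calc$-rigid \cite{PV14a,PV14b}. The first groups all of whose actions are stably $W^*$-superrigid were found by Houdayer, Popa and Vaes \cite{HPV13}.

Let $S=S_{g,k}$ be a connected, compact, orientable surface of genus $g$ with $k$ boundary components. Let $\Mod(S)$ be its mapping class group, where isotopies may move the boundary. Kida proved that all free, ergodic, p.m.p.\ actions of $\Mod(S)$ are stably $OE$-superrigid if $3g+k-4>0$ \cite{Ki08,Ki10}. Chifan and Kida \cite{CK15} extended this to three normal subgroups: the pure surface braid group $P(S)$, the Torelli group $\mathcal I(S)$ and the Johnson kernel $\mathcal K(S)$.

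Less has been known about the von Neumann algebras. Stable $W^*$-superrigidity was obtained for $P(S)$, and for $\Mod(S)$, $\mathcal I(S)$ and $\mathcal K(S)$ in genus at most two \cite{CIK15,CK15}. The method presents these groups as iterated extensions of hyperbolic groups and free products, and it does not reach the other cases. It is conjectured in \cite[Section 7]{CK15} that the conclusion holds for $\mathcal I(S)$ and $\mathcal K(S)$ whenever $g\geq3$. For arbitrary genus, Horbez, Huang and L\'ecureux \cite{HHL20} proved rigidity within the class of weakly compact actions. We prove the conjecture, together with its analogue for the whole mapping class group.

\begin{main}\label{main1}
Let $S=S_{g,k}$ and let $\Gamma$ be one of the following groups:
\begin{enumerate}
\item[(i)] $\Mod(S)$, where $3g+k-4>0$;
\item[(ii)] $P(S)$, where $g\geq2$ and $k\geq2$;
\item[(iii)] $\mathcal I(S)$, where $g\geq3$; or $g=2$, $k\geq1$; or $g=1$, $k\geq3$;
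\item[(iv)] $\mathcal K(S)$, where $g\geq3$; or $g=2$, $k\geq2$; or $g=1$, $k\geq3$.
\end{enumerate}
Then every free, ergodic, p.m.p.\ action of $\Gamma$ is stably $W^*$-superrigid. The same holds for finite direct products of groups from {\rm(i)}, and for finite direct products of groups from {\rm(ii)--(iv)}.
\end{main}

Thus $OE$ can be replaced by $W^*$ in the main superrigidity theorem of \cite{CK15}, throughout its range. We take the orbit equivalence part of Theorem \ref{main1} from \cite{Ki08,CK15}. Our contribution is the uniqueness of the Cartan subalgebra.

Boutonnet, Ioana and Peterson \cite{BIP21} showed that a group is $\calc$-rigid if it is both properly proximal and weakly amenable in the sense of Cowling and Haagerup \cite{CH89}. The first property was established for the groups above in \cite{HHL20}. The second is known for hyperbolic groups \cite{Oz08}, for groups acting properly on finite-dimensional CAT(0) cube complexes \cite{GH10}, and for certain relatively hyperbolic groups \cite{GRT26}. Most of this paper is devoted to proving it for mapping class groups.

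\begin{main}\label{main2}
The group $\Mod(S_{g,k})$ is weakly amenable for all $g$ and $k$.
\end{main}

Weak amenability passes to subgroups. Hence Artin's braid groups, and more generally mapping class groups with the boundary fixed pointwise, are weakly amenable as well. We also obtain a complete description of the $\calc$-rigid subgroups. Recall that the \emph{FC-center} of a group is the subgroup of elements with finite conjugacy class.

\begin{mcor}\label{main3}
An infinite subgroup of $\Mod(S)$ is $\calc$-rigid if and only if its FC-center is finite.
\end{mcor}

This covers every subgroup containing two independent pseudo-Anosov elements, for instance every term of the Johnson filtration when $g\geq3$. We do not address the $OE$-superrigidity of the terms beyond $\mathcal K(S)$, and we do not determine the Cowling--Haagerup constant of $\Mod(S)$.

\subsection{Comments on the proofs}
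Our model is Ozawa's proof \cite{Oz08} that the kernels $t^{d(x,y)}$, $0<t<1$, are uniformly bounded Schur multipliers on a hyperbolic graph of bounded degree. Bounded degree supplies two facts. First, nearby geodesics pass through a set of bounded size. Second, the relation $d(x,y)\leq r$ is a Schur multiplier. For curve graphs, Bowditch's theorem on tight geodesics \cite{Bo08} replaces the first fact.

The replacement for the second is the main new ingredient. We show that if $H_1,\dots,H_m$ are subgroups of $\Mod(S)$ supported on subsurfaces, as in Definition \ref{def-basic}, then the indicator function of $H_1\cdots H_m$ is a Herz--Schur multiplier (Theorem \ref{thm-words}). The proof is a confluence argument of Church--Rosser type for the projections of a base point to cosets. Relations of this kind were studied earlier by Disarlo, Koberda and de la Nuez Gonz\'alez \cite{DKN20}, who proved that the theory of the curve graph is $\omega$-stable. We do not use their results.

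We then treat the orbits of subsurfaces one at a time, from $S$ down to the annuli, using the coloring of Bestvina, Bromberg and Fujiwara \cite{BBF15}. The same scheme of successive coned-off spaces was used by Behrstock, Hagen and Sisto \cite{BHS17} to bound asymptotic dimension. At each stage we work inside a ball of the previous coned-off Cayley graph. The coarseness of subsurface projections causes errors which depend on the radius of the ball. By Theorem \ref{thm-words} these errors are Schur multipliers, so their effect vanishes as $t\to1$. The resulting bound does not depend on the radius.

\subsection{Organization of the paper}
Section \ref{sec-pre} collects the facts we quote. Section \ref{sec-words} treats products of subsurface subgroups. Section \ref{sec-cone} reduces Theorem \ref{main2} to Proposition \ref{prop-step}, which is proved in Sections \ref{sec-curve} and \ref{sec-step}. Section \ref{sec-w} contains the applications to von Neumann algebras.

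\section{Preliminaries}\label{sec-pre}

\subsection{Schur multipliers}
We refer to \cite[Section 12.3 and Appendix D]{BO08}. A kernel $\varphi\colon I\times J\to\mathbb C$ is a \emph{Schur multiplier} if $\varphi(x,y)=\langle v(x),w(y)\rangle$ for bounded maps $v,w$ into a Hilbert space. Its norm $\|\varphi\|$ is the infimum of $\sup\|v\|\sup\|w\|$. This norm is submultiplicative for pointwise products, and it is the supremum of the norms on finite rectangles. It does not increase under composition with maps $I'\to I$ and $J'\to J$. A positive definite kernel with diagonal $1$, such as the indicator of equality, has norm $1$. Taking direct sums of Hilbert spaces gives
\begin{equation}\label{eq-sum}
\Big\|\sum_\lambda u_\lambda(x)v_\lambda(y)\varphi_\lambda(x,y)\Big\|
\leq\sup_\lambda\|\varphi_\lambda\|\;\sup_x\|(u_\lambda(x))_\lambda\|_2\;\sup_y\|(v_\lambda(y))_\lambda\|_2
\end{equation}
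for scalar functions $u_\lambda,v_\lambda$. Here the norm of $\varphi_\lambda$ may be computed on the product of the supports of $u_\lambda$ and $v_\lambda$. In particular, for $F\in\ell^2(\mathbb Z)$ the kernel $F(b-a)$ on $\mathbb Z\times\mathbb Z$ has norm at most $\|F\|_2$.

For a function $\phi$ on a countable group $G$, let $\|\phi\|_\cb$ be the norm of the kernel $\phi(x^{-1}y)$. For $B\subset G$, let $\|\phi\|_B$ be the norm of its restriction to $B\times B$. The group $G$ is \emph{weakly amenable} if there are finitely supported functions $\phi_n\to1$ pointwise with $\sup_n\|\phi_n\|_\cb<\infty$. This property holds for free groups. It passes to subgroups, to finite direct products and to finite index overgroups.

\begin{definition}
A kernel is \emph{tame} if it takes finitely many values and the indicator of each level set is a Schur multiplier. A subset of $I\times J$ is \emph{tame} if its indicator is. A kernel defined on a tame subset is \emph{tame} if its extension by zero is.
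\end{definition}

Tame sets form a Boolean algebra, and any function of finitely many tame kernels is tame. Finite-valued functions of one variable are tame, and so are the sets $\{(x,y):\alpha(x)=\beta(y)\}$ for arbitrary maps $\alpha,\beta$. If $e$ is tame and integer-valued, then $\zeta^e$ is a Laurent polynomial in $\zeta$ whose coefficients are Schur multipliers. Hence
\begin{equation}\label{eq-tame}
\|\zeta^e-1\|\to0\quad\text{as }\zeta\to1.
\end{equation}

\subsection{Subsurface projections}
If $3g+k-4\leq0$, then $\Mod(S)$ is finite or virtually free, and Theorem \ref{main2} holds. We therefore assume $3g+k-4>0$ until the end of Section \ref{sec-step}.

Put $\xi(S_{g,k})=3g+k-3$. A \emph{domain} is the isotopy class of a connected essential subsurface $Y\subset S$ which either satisfies $\xi(Y)\geq1$ or is an annulus around an essential curve. We put $\xi=0$ for annuli, and we allow $Y=S$. We write $\partial Y$ for the multicurve of those boundary components of $Y$ that are essential in $S$.

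Write $U\nest Y$ if $U$ can be isotoped into $Y$. This includes the annuli around the curves of $\partial Y$, and it implies $U=Y$ or $\xi(U)<\xi(Y)$. Two domains are \emph{disjoint} if they have disjoint representatives. They \emph{overlap} if they are neither disjoint nor nested. A multicurve \emph{cuts} $U$ if it cannot be isotoped off $U$. Thus $\partial Y$ cuts $U$ exactly when $U$ is not disjoint from $Y$ and $U\not\nest Y$.

A \emph{system} is a finite set $Z$ of pairwise disjoint domains. We write $U\nest Z$ if $U\nest Y$ for some $Y\in Z$, and $\partial Z$ for the union of the $\partial Y$. Let $M(Y)<\Mod(S)$ be the group of classes supported in $Y$, and let $M(Z)$ be the group generated by the commuting groups $M(Y)$, $Y\in Z$.

For every set $\mathcal U$ of domains there is a smallest system $\Fill(\mathcal U)$ in which all members of $\mathcal U$ are nested, namely the subsurface that they fill \cite[Section 2.1]{BKMM12}. A domain which is disjoint from all members of $\mathcal U$ is disjoint from all members of $\Fill(\mathcal U)$.

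Let $\calc(Y)$ be the curve graph of a domain $Y$, and let $\pi_Y$ be the subsurface projection of Masur and Minsky \cite{MM00}. Fix a complete marking $\mu$ and put $\pi_Y(x)=\pi_Y(x\mu)$ for $x\in\Mod(S)$. Let $A$ and $A'$ be mapping classes, or multicurves cutting $Y$. Then $d_Y(A,A')$ denotes the diameter of $\pi_Y(A)\cup\pi_Y(A')$. It satisfies the triangle inequality and $d_{xY}(xA,xA')=d_Y(A,A')$. We write $\dist$ for the usual infimal distance between vertices or sets of vertices of $\calc(Y)$, and $B(a,r)$ for closed balls.

The following facts are standard; see \cite{MM00}, \cite{Be06} and \cite[Sections 2--4]{BKMM12}. The constant $c$ depends only on $S$.
\begin{enumerate}
\item[(H1)] If $\sigma,\sigma'$ are disjoint multicurves cutting $Y$, then $d_Y(\sigma,\sigma')\leq c$. For a fixed mapping class or multicurve $A$, the number $d_Y(1,A)$ is bounded as $Y$ varies. Conversely, for each $L$ only finitely many mapping classes and curves $A$ satisfy $d_Y(1,A)\leq L$ whenever the left side is defined.
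\item[(H2)] If $U$ and $V$ overlap, and $A$ is a mapping class or a multicurve cutting both, then $\min\{d_U(A,\partial V),d_V(A,\partial U)\}\leq c$.
\item[(H3)] If $d_U(x,y)>2c$ and $\partial U$ cuts $V$, then $d_V(x,\partial U)\leq d_V(x,y)+c$.
\item[(H4)] Let $Z$ be a system and $H$ a finite index subgroup of $M(Z)$. There is a constant $c_H$ such that
\begin{enumerate}
\item[(a)] $d_U(1,h)\leq c_H$ for all $h\in H$ and all $U\not\nest Z$;
\item[(b)] for each $x\in\Mod(S)$ there is $h\in H$ with $d_U(h,x)\leq c_H$ for all $U\nest Z$.
\end{enumerate}
\item[(H5)] If $Y$ is an annulus and $D_Y$ is the Dehn twist about its core, then $d_Y(x,D_Y^mx)$ differs from $|m|$ by at most $c$.
\end{enumerate}
Here (H1) contains the distance formula, and (H2) is Behrstock's inequality. Fact (H3) follows from (H2) if $U$ and $V$ overlap, and from the bounded geodesic image theorem if $U\nest V$. Fact (H4) is the description of product regions by projections.

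\begin{theorem}[\cite{BBF15}]\label{thm-bbf}
There is a finite index subgroup $G<\Mod(S)$ such that distinct domains in the same $G$-orbit overlap. For each $G$-orbit $\bY$ of domains and each $L>0$, the group $G$ acts isometrically on a pointed metric space $(\mathcal X,o)$ of finite asymptotic dimension such that, for $E\subset G$:
\begin{enumerate}
\item[(i)] if $d_Y(1,x)\leq L$ for all $x\in E$ and $Y\in\bY$, then $Eo$ is bounded;
\item[(ii)] if $Eo$ is bounded, then $\sup\{d_Y(1,x):x\in E,\ Y\in\bY\}<\infty$.
\end{enumerate}
\end{theorem}

The subgroup is constructed in \cite[Section 5]{BBF15}. The space is the quasi-tree of curve graphs $\calc_K(\bY)$, with $K$ large compared with $L$. Its asymptotic dimension is finite by \cite[Theorem B]{BBF15} and \cite{BF08}, and (i) and (ii) follow from the distance estimates of \cite[Section 4]{BBF15}. We fix $G$ from now on.

\begin{theorem}[\cite{MM99,Bo08}]\label{thm-bow}
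Let $Y$ be a non-annular domain. Then $\calc(Y)$ is hyperbolic. For each $r$ there is $N$ with the following property. If $\dist(a,b)\geq N$, then there is a set $T$ of at most $N$ vertices such that any vertex of $B(a,r)$ and any vertex of $B(b,r)$ are joined by a geodesic meeting $T$.
\end{theorem}

For $\xi(Y)\geq2$, take for $T$ the vertices near the midpoint of $a$ and $b$ that lie on tight geodesics between the two balls. Their number is bounded by \cite[Theorem 1.2]{Bo08}. For $\xi(Y)=1$ the graph is the Farey graph, and one takes the endpoints of an edge separating the two balls.

\section{Products of subsurface subgroups}\label{sec-words}

\begin{definition}\label{def-basic}
A \emph{subsurface subgroup} with support $Z$ is a finite index subgroup of $M(Z)$, where $Z$ is a system. A subset of $\Mod(S)$ is \emph{basic} if it is a finite union of sets $f_0H_1f_1\cdots H_mf_m$, where $m\geq0$, the $f_j$ are mapping classes and the $H_j$ are subsurface subgroups.
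\end{definition}

Products and finite unions of basic sets are basic. The stabilizer of a multicurve $\sigma$ contains $M(Z)$ with finite index, where $Z$ consists of the annuli around $\sigma$ and the complementary components other than pairs of pants. So every finite index subgroup of this stabilizer is basic. The goal of this section is the following.

\begin{theorem}\label{thm-words}
Let $A\subset\Mod(S)$ be basic. There are finitely many pairs of maps $\alpha_j,\beta_j\colon\Mod(S)\to\Mod(S)$ such that $x^{-1}y\in A$ if and only if $\alpha_j(x)=\beta_j(y)$ for some $j$. In particular, $\{(x,y):x^{-1}y\in A\}$ is tame.
\end{theorem}

\subsection{Gate maps}

\begin{lem}\label{lem-support}
Fix $L\geq2c$, and put $W(x)=\Fill\{U:d_U(1,x)>L\}$ for $x\in\Mod(S)$. Then $W(x)$ takes only finitely many values, and there is a finite set $F$ such that $x\in M(W(x))F$ for all $x$.
\end{lem}

\begin{proof}
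Write $W=W(x)$. Let $\gamma$ be a curve of $\partial W$ and let $V$ be a domain cut by $\gamma$. Then $V\not\nest W$, so $d_V(1,x)\leq L$. Also, $V$ is not disjoint from all members of $W$. So there is a domain $U$ with $d_U(1,x)>L$ which is not disjoint from $V$. Since $V\not\nest U$, the multicurve $\partial U$ cuts $V$, and it is disjoint from $\gamma$. By (H3) and (H1) we get $d_V(1,\gamma)\leq L+2c$. By (H1), $\gamma$ lies in a finite set independent of $x$. Hence $W$ does too.

By (H4b), choose $h\in M(W)$ with $d_U(h,x)\leq c_{M(W)}$ for all $U\nest W$. For all other $U$, (H4a) gives $d_U(h,x)\leq c_{M(W)}+L$. By (H1), $h^{-1}x$ lies in a finite set independent of $x$.
\end{proof}

Let $H$ be a subsurface subgroup with support $Z$. Applying (H4b) to $x^{-1}$, we can choose in each coset $xH$ a point $\gate_H(x)$, depending only on the coset, such that
\[
d_U(\gate_H(x),1)\leq c_H\quad\text{for all }U\nest xZ.
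\]
We call $\gate_H$ the \emph{gate map} of $H$. The next lemma compares two gates of the same point.

\begin{lem}\label{lem-diamond}
Let $H_1,H_2$ be subsurface subgroups. There are finitely many cosets $H'f\subset H_1H_2$ of subsurface subgroups $H'$ such that, for every $z\in\Mod(S)$, one of them contains $\gate_{H_1}(z)^{-1}\gate_{H_2}(z)$.
\end{lem}

\begin{proof}
Let $Z_1,Z_2$ be the supports, and put $Z_0=\Fill\{U:U\nest Z_1,\ U\nest Z_2\}$. Then $U\nest Z_0$ if and only if $U\nest Z_1$ and $U\nest Z_2$. The group $H_0=M(Z_0)\cap H_1\cap H_2$ is a subsurface subgroup with support $Z_0$. Replacing $z$ by $\gate_{H_0}(z)$ changes neither $\gate_{H_1}(z)$ nor $\gate_{H_2}(z)$, so we assume $z=\gate_{H_0}(z)$.

Put $o=z^{-1}$ and $h_j=z^{-1}\gate_{H_j}(z)\in H_j$. There is $C\geq c$, independent of $z$, such that for $j=1,2$:
\begin{align*}
&d_U(1,o)\leq C\ \text{ if }U\nest Z_0, && d_U(h_j,o)\leq C\ \text{ if }U\nest Z_j,\\
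&d_U(1,h_j)\leq C\ \text{ if }U\not\nest Z_j, && d_U(1,\partial Z_j)\leq C\ \text{ if $\partial Z_j$ cuts }U.
\end{align*}
Let $\mathcal U_j=\{U:d_U(1,h_j)>5C\}$. If $U\in\mathcal U_1$, then $U\nest Z_1$ and $d_U(1,o)>4C$. Hence $U\not\nest Z_0$, and so $U\not\nest Z_2$. The symmetric statement holds for $\mathcal U_2$.

We claim that any $U\in\mathcal U_1$ and $V\in\mathcal U_2$ are disjoint. They are not nested, by the previous paragraph. Suppose they overlap. Then $U$ is not disjoint from the member of $Z_2$ containing $V$, and it is not nested in that member. So $\partial Z_2$ cuts $U$. Since $\partial V$ is disjoint from $\partial Z_2$, we get $d_U(1,\partial V)\leq2C$, and therefore $d_U(o,\partial V)>2C$. By symmetry $d_V(o,\partial U)>2C$. This contradicts (H2) and proves the claim.

Put $W_j=\Fill(\mathcal U_j)$ and $H_j'=M(W_j)\cap H_j$. Since $M(W_j)<M(Z_j)$, the group $H_j'$ has finite index in $M(W_j)$. By the claim, $W_1\cup W_2$ is a system and the groups $H_1'$ and $H_2'$ commute. So $H_1'H_2'$ is a subsurface subgroup. By Lemma \ref{lem-support}, there are finitely many possibilities for $W_j$, and $h_j\in H_j'f_j$ with $f_j$ in a finite set independent of $z$. Necessarily $f_j\in H_j$. Therefore
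\[
\gate_{H_1}(z)^{-1}\gate_{H_2}(z)=h_1^{-1}h_2\in f_1^{-1}H_1'H_2'f_2\subset H_1H_2.
\]
The set in the middle is a coset of the subsurface subgroup $f_1^{-1}H_1'H_2'f_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-words}}
A \emph{descent} $\alpha$ is a finite sequence of gate maps and right translations, identified with the map obtained by applying them in order. Let $[\alpha]\subset\Mod(S)$ be the product of the corresponding subgroups and elements, in the same order. Then $\alpha(x)\in x[\alpha]$.

A pair of descents $(\alpha,\beta)$ is \emph{sound} for a set $A$ if $[\alpha][\beta]^{-1}\subset A$. In that case, $\alpha(x)=\beta(y)$ implies $x^{-1}y\in A$.

\begin{lem}\label{lem-strip}
Let $\beta$ be a descent and $H$ a subsurface subgroup. There are finitely many pairs $(\alpha',\beta')$, sound for $[\beta]^{-1}H$, such that whenever $y\in zH$, one of them satisfies $\alpha'(\beta(z))=\beta'(y)$.
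\end{lem}

\begin{proof}
We use induction on the number of gate maps in $\beta$. If $\beta(z)=zf$, take $\alpha'(w)=\gate_H(wf^{-1})$ and $\beta'=\gate_H$.

Otherwise write $\beta(z)=\beta_1(\gate_{H_1}(zf))$, where $\beta_1$ has fewer gate maps. Put $H_2=f^{-1}Hf$. For $y\in zH$, let
\[
z_1=\gate_{H_1}(zf),\qquad y_1=\gate_{H_2}(yf)=\gate_{H_2}(zf).
\]
By Lemma \ref{lem-diamond}, we have $y_1f'^{-1}\in z_1H'$ for one of finitely many cosets $H'f'\subset H_1H_2$. Apply the induction hypothesis to $\beta_1$ and $H'$. We get $\alpha'(\beta_1(z_1))=\beta''(y_1f'^{-1})$ for one of finitely many pairs $(\alpha',\beta'')$ that are sound for $[\beta_1]^{-1}H'$.

Define $\beta'(y)=\beta''(\gate_{H_2}(yf)f'^{-1})$. Then $\alpha'(\beta(z))=\beta'(y)$, and
\[
[\alpha'][\beta']^{-1}\subset[\beta_1]^{-1}H'f'H_2f^{-1}\subset[\beta_1]^{-1}H_1H_2f^{-1}=[\beta]^{-1}H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-words}]
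Call $A$ \emph{good} if there are finitely many pairs $(\alpha,\beta)$, sound for $A$, such that whenever $x^{-1}y\in A$, one of them satisfies $\alpha(x)=\beta(y)$. It suffices to show that basic sets are good. The set $\{1\}$ is good, and finite unions of good sets are good. If $A$ is good, then so is $Af$: replace $\beta$ by $y\mapsto\beta(yf^{-1})$.

It remains to show that $AH$ is good if $A$ is good and $H$ is a subsurface subgroup. Suppose $x^{-1}z\in A$ and $y\in zH$. Then $\alpha(x)=\beta(z)$ for one of the given pairs. Lemma \ref{lem-strip} gives $\alpha'(\alpha(x))=\beta'(y)$ for one of finitely many pairs $(\alpha',\beta')$. Finally,
\[
[\alpha][\alpha'][\beta']^{-1}\subset[\alpha][\beta]^{-1}H\subset AH.\qedhere
\]
\end{proof}

\subsection{Balls in curve graphs}

\begin{lem}\label{lem-balls}
Let $Y$ be a non-annular domain, $P$ its stabilizer in $G$, and $H=G\cap M(Y)$. Let $a,b$ be vertices of $\calc(Y)$ and let $m\geq0$.
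\begin{enumerate}
\item[(i)] The set $\{u\in P:\dist(a,ub)\leq m\}$ is basic.
\item[(ii)] The set $\{u\in H:\dist(a,ub)\leq m\}$ is a finite union of finite products of elements of $G$ and groups $G\cap M(U)$ with $U\nest Y$ and $U\neq Y$.
\item[(iii)] The set $\{(q,q'):\dist(q,q')\leq m\}\subset\calc(Y)\times\calc(Y)$ is tame.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q$ be $P$ or $H$, and put $Q(a,b,m)=\{u\in Q:\dist(a,ub)\leq m\}$. The group $Q$ has finitely many orbits of vertices and of oriented edges in $\calc(Y)$. The set $Q(a,b,0)$ is empty or a coset of the stabilizer $Q_a$. If $a_1,\dots,a_s$ represent the $Q_a$-orbits of neighbors of $a$, then
\[
Q(a,b,m+1)=Q(a,b,m)\cup\bigcup_{l}Q_a\,Q(a_l,b,m).
\]
So $Q(a,b,m)$ is a finite union of finite products of vertex stabilizers and elements of $Q$.

The group $P_a$ has finite index in the stabilizer of $\partial Y\cup a$, which gives (i). The group $H_a$ contains $\prod_U(G\cap M(U))$ with finite index, where $U$ runs over the annuli around $\partial Y\cup a$ and the components of $Y\setminus a$ other than pairs of pants. This gives (ii).

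For (iii), write $q=ua$ and $q'=u'b$, with $u,u'\in P$ and with $a,b$ in a finite set of orbit representatives. Then $\dist(q,q')\leq m$ if and only if $u^{-1}u'\in P(a,b,m)$. Apply (i) and Theorem \ref{thm-words}.
\end{proof}

\section{Coned-off Cayley graphs}\label{sec-cone}

Let $Y_1=S,Y_2,\dots,Y_\nu$ represent the $G$-orbits of domains, ordered so that $\xi(Y_i)$ is non-increasing. Put $\bY_i=GY_i$ and $H_i=G\cap M(Y_i)$. Fix a finite symmetric generating set $F$ of $G$ containing $1$. For $0\leq i\leq\nu$, let
\[
\Sigma_i=F\cup H_{i+1}\cup\dots\cup H_\nu,
\]
and let $|\cdot|_i$ be the associated word length. The balls $\Sigma_i^r$ are basic. We have $\Sigma_0=G$, while $\Sigma_\nu$ is finite.

Fix $1\leq i\leq\nu$ and consider the Cayley graph of $G$ with respect to $\Sigma_{i-1}$. For $Y\in\bY_i$, an edge $(x,x')$ is a \emph{$Y$-edge} if $xY_i=Y$ and $x^{-1}x'\in H_i$. In that case $x'Y_i=Y$ and $x'x^{-1}\in G\cap M(Y)$. An edge is a $Y$-edge for at most one $Y$.

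\begin{lem}\label{lem-edge}
There is a constant $c_1\geq c$ such that the following hold in this Cayley graph.
\begin{enumerate}
\item[(i)] Let $Y\in\bY_i$. If $x$ and $y$ are joined by a path of length $m$ without $Y$-edges, then $d_Y(x,y)\leq c_1(m+1)$.
\item[(ii)] For each $Y\in\bY_i$, a geodesic contains at most one $Y$-edge.
\item[(iii)] For all $r$ and $L$, the length $|\cdot|_i$ is bounded on the set of $x\in\Sigma_{i-1}^r$ that satisfy $d_Y(1,x)\leq L$ for all $Y\in\bY_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For an edge $(x,xs)$ we have $d_Y(x,xs)=d_{x^{-1}Y}(1,s)$. By (H1) and (H4a), this is uniformly bounded unless $s\in H_j$ and $x^{-1}Y\nest Y_j$ for some $j\geq i$. By the ordering, the latter forces $x^{-1}Y=Y_j$ and $j=i$, so the edge is a $Y$-edge.

(ii) Suppose that $(x_{a-1},x_a)$ and $(x_{b-1},x_b)$ are $Y$-edges of a path, with $a<b$. Multiply $x_a,\dots,x_{b-1}$ on the left by $x_{a-1}x_a^{-1}\in G\cap M(Y)$. The first $Y$-edge collapses. The new position of $x_{b-1}$ still lies in $x_bH_i$. We obtain a shorter path with the same endpoints.

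(iii) Take a geodesic from $1$ to $x$, and let $(u,uh)$ be a $Y$-edge on it. By (i) and (ii),
\[
d_{Y_i}(1,h)=d_Y(u,uh)\leq L+2c_1(r+1).
\]
If $Y_i$ is an annulus, then $h$ lies in a finite set by (H5). Otherwise $|h|_i$ is bounded by Lemma \ref{lem-balls}(ii), because each proper subdomain of $Y_i$ lies in some $\bY_j$ with $j>i$. The remaining edges of the geodesic are labeled by elements of $\Sigma_i$.
\end{proof}

\begin{lem}\label{lem-asdim}
For each $i$, the group $G$ has finite asymptotic dimension for the metric $|x^{-1}y|_i$.
\end{lem}

\begin{proof}
For $i=0$ the metric is bounded, so let $i\geq1$. By (H1) and (H4a), there is $L$ such that $d_Y(1,s)\leq L$ for all $s\in\Sigma_i$ and all $Y\in\bY_1\cup\dots\cup\bY_i$. Let $\mathcal X_j$ be the space given by Theorem \ref{thm-bbf} for $\bY_j$ and $L$. The orbit map $G\to\mathcal X_1\times\dots\times\mathcal X_i$ is Lipschitz by Theorem \ref{thm-bbf}(i).

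Suppose that $E\subset G$ has bounded image. By Theorem \ref{thm-bbf}(ii), its projections to the members of $\bY_1\cup\dots\cup\bY_i$ are uniformly bounded. Applying Lemma \ref{lem-edge}(iii) repeatedly, we see that $E$ is bounded for $|\cdot|_1$, then for $|\cdot|_2$, and finally for $|\cdot|_i$. So the orbit map is a coarse embedding into a space of finite asymptotic dimension.
\end{proof}

\begin{lem}\label{lem-local}
For each $i$ there is a constant $\Delta_i$ with the following property. Given $r$, for all sufficiently large $n$ we have
\[
\|\Phi\phi\|_\cb\leq\Delta_i\|\Phi\|_\cb\|\phi\|_{\Sigma_i^n}
\]
for all functions $\Phi,\phi$ on $G$ with $\Phi$ supported in $\Sigma_i^r$.
\end{lem}

\begin{proof}
Let $\Delta_i-1$ be the asymptotic dimension in Lemma \ref{lem-asdim}. Partition $G$ into uniformly bounded sets, grouped into $\Delta_i$ families, so that distinct sets in one family are at distance greater than $2r$. For a set $E$ of the partition, put $E^+=E\Sigma_i^r$. The sets $E^+$ coming from one family are disjoint. For large $n$, each $E^+$ lies in a left translate of $\Sigma_i^n$. By \eqref{eq-sum}, the kernel
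\[
\sum_E1_E(x)1_{E^+}(y)\phi(x^{-1}y)
\]
has norm at most $\Delta_i\|\phi\|_{\Sigma_i^n}$. It equals $\phi(x^{-1}y)$ whenever $x^{-1}y\in\Sigma_i^r$.
\end{proof}

The next proposition is proved in Section \ref{sec-step}. Its essential point is that the constant does not depend on $n$.

\begin{prop}\label{prop-step}
For each $1\leq i\leq\nu$ there is a constant $\Lambda_i$ with the following property. Let $n\geq1$ and $B=\Sigma_{i-1}^n$, let $E\subset B$ be finite, and let $\varepsilon>0$. Then there is a function $\phi\colon G\to[0,1]$ whose support is bounded for $|\cdot|_i$, such that $\phi\geq1-\varepsilon$ on $E$ and $\|\phi\|_B\leq\Lambda_i$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main2}, assuming Proposition \ref{prop-step}]
Fix a finite set $E\subset G$ and $\varepsilon\in(0,1)$. Put $\Phi_0=1$. Suppose that $\Phi_{i-1}$ has been constructed and is supported in $\Sigma_{i-1}^r$. Choose $n$ so large that Lemma \ref{lem-local} applies to $\Sigma_{i-1}$ and $r$, and that $E\subset\Sigma_{i-1}^n$. Let $\phi$ be given by Proposition \ref{prop-step}, and put $\Phi_i=\Phi_{i-1}\phi$.

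The function $\Phi_\nu$ is finitely supported, satisfies $(1-\varepsilon)^\nu\leq\Phi_\nu\leq1$ on $E$, and has
\[
\|\Phi_\nu\|_\cb\leq\prod_{i=1}^\nu\Delta_{i-1}\Lambda_i.
\]
This bound does not depend on $E$ or $\varepsilon$. Hence $G$ is weakly amenable, and so is $\Mod(S)$.
\end{proof}

\section{Gromov products in curve graphs}\label{sec-curve}

Throughout this section, $\calc$ is the curve graph of a non-annular domain. We fix a base vertex $o$ and write $(a|b)$ for the Gromov product at $o$. We choose an integer $\delta\geq1$ such that the following hold for every choice of $o$:
\begin{itemize}
\item $(a|b)\geq\min\{(a|a'),(a'|b)\}-\delta$ for all $a,a',b$;
\item geodesics from $o$ to $a$ and to $b$ are $\delta$-close at equal times up to time $(a|b)$.
\end{itemize}

\begin{lem}\label{lem-gateway}
For each $r$ there is an integer $N(r)$ with the following property. Let $m$ be a vertex. Let $A$ be a non-empty set of vertices of diameter at most $\rho$, with $\dist(m,A)\geq N(r)+\rho$. Then there are vertices $q_1,\dots,q_{N(r)}\in B(m,N(r))$ such that
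\[
\dist(A,p)=\min_l\big(\dist(A,q_l)+\dist(q_l,p)\big)\quad\text{for all }p\in B(m,r).
\]
\end{lem}

\begin{proof}
We may assume $r\geq2\delta$. Let $N>r+2\delta$ satisfy Theorem \ref{thm-bow} for $r$, and put $N(r)=N+3r$. Fix $a\in A$, and let $b$ be the vertex at distance $N$ from $m$ on a geodesic from $m$ to $a$. Let $T$ be given by Theorem \ref{thm-bow} for $m$ and $b$. We may assume $T\subset B(m,N+3r)$.

Given $p\in B(m,r)$, take a shortest path from $p$ to $A$, ending at $a'$. The vertex $b$ is more than $2\delta$ away from the geodesics $[m,p]$ and $[a,a']$. Since quadrilaterals are $2\delta$-slim, the path meets $B(b,r)$. Replace its initial segment by a geodesic through $T$. This shows that the vertices of $T$, listed with repetitions, have the required property.
\end{proof}

\begin{prop}\label{prop-threshold}
There are constants $C_0=C_0(\calc)$ and $K_0=K_0(\calc,\rho)$ with the following property. Let $(A_x)_{x\in I}$ be a family of non-empty sets of vertices, each of diameter at most $\rho$. Suppose that for each $m$ the indicator of $\{(q,x):\dist(q,A_x)\leq m\}$ has finite norm, at most $b(m)$. Fix an integer $K\geq K_0$, and put
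\[
\ell(x)=\dist(o,A_x),\qquad\kappa(x,y)=\ell(x)+\ell(y)-\big(\dist(A_x,A_y)-K\big)_+\geq0.
\]
Let $\theta_j$ be the indicator of $\{\kappa\geq j\}$. Then there is an integer $C_1$, depending only on $\calc$, $\rho$, $K$ and $b$, such that for all $j\geq1$:
\begin{enumerate}
\item[(i)] $\theta_j(x,y)=0$ unless $2\ell(x)\geq j-C_1$ and $2\ell(y)\geq j-C_1$;
\item[(ii)] $\|\theta_j\|\leq C_1$;
\item[(iii)] the restriction of $\theta_j$ to $\{x:2\ell(x)\geq j+C_1\}^2$ has norm at most $C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\dist(A_x,A_y)\geq|\ell(x)-\ell(y)|-\rho$, we have $\kappa\leq2\min\{\ell(x),\ell(y)\}+\rho+K$. This gives (i). If $j\leq K$, then $\theta_j$ is the indicator of $\{\ell(x)+\ell(y)\geq j\}$, and (ii) and (iii) are clear.

Suppose now that $s=j-K>0$, and put $i=\lfloor s/2\rfloor$. Then $\theta_j$ is the indicator of $E\cap\{\ell(x)+\ell(y)\geq j\}$, where
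\[
E=\{(x,y):\dist(A_x,A_y)\leq\ell(x)+\ell(y)-s\}.
\]
On $E$ we have $\ell(x),\ell(y)\geq i-\rho$, so we discard all indices with $\ell<i-\rho$. The condition $\ell(x)+\ell(y)\geq j$ then depends only on the values of $\min\{\ell-i,K+\rho+1\}$ at $x$ and $y$. Its indicator therefore has norm bounded in terms of $K$ and $\rho$.

For each $x$, choose a point $a_x\in A_x$ closest to $o$. Let $m_x$ be the vertex at time $\min\{i,\ell(x)\}$ on a geodesic from $o$ to $a_x$. Put $r_0=6\delta+2$ and $r_1=r_0+4\rho$.

\medskip\noindent\emph{Claim.} If $(x,y)\in E$, then there is a vertex $p\in B(m_x,r_1)\cap B(m_y,r_1)$ with
\begin{equation}\label{eq-p}
\dist(A_x,p)+\dist(p,A_y)\leq\ell(x)+\ell(y)-s.
\end{equation}
If moreover $\ell(x),\ell(y)\geq i+\rho+3\delta+1$, then $r_1$ can be replaced by $r_0$.

\medskip
If $(a_x|a_y)\geq i+\delta+1$, take for $p$ the vertex at time $i+\delta+1$ on $[o,a_x]$. It is $\delta$-close to the corresponding vertex of $[o,a_y]$, and the claim follows.

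Suppose that $(a_x|a_y)<i+\delta+1$. Choose $b_x\in A_x$ and $b_y\in A_y$ realizing $\dist(A_x,A_y)$. Since $(x,y)\in E$, we have $(b_x|b_y)\geq i$. Let $u_x$ and $u_y$ be the vertices at time $i$ on $[o,b_x]$ and $[o,b_y]$. Some vertex $p$ of $[b_x,b_y]$ lies within $(b_x|b_y)-i+2\delta+1$ of both $u_x$ and $u_y$. This vertex satisfies \eqref{eq-p}.

In general we have $(b_x|b_y)\leq(a_x|a_y)+2\rho$ and $(a_x|b_x)\geq i-\rho$. The second inequality gives $\dist(u_x,m_x)\leq\delta+2\rho$. Hence $\dist(p,m_x)\leq r_1$, and likewise for $y$. Under the additional assumption, both $(a_x|b_x)$ and $(a_y|b_y)$ are at least $i+3\delta+1$. Then $\dist(u_x,m_x)\leq\delta$, and hyperbolicity forces $(b_x|b_y)<i+3\delta+1$. Hence $\dist(p,m_x)\leq r_0$, and likewise for $y$. The claim is proved.

\medskip
Let $r=r_1$ and $N=N(r)$. Call $x$ \emph{long} if $\ell(x)\geq i+N+\rho$. For long $x$, let $q_l(x)$ be the vertices given by Lemma \ref{lem-gateway} for $m_x$ and $A_x$. Put
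\[
\lambda_l(x)=\ell(x)-i-\dist(A_x,q_l(x))\in[-N,N].
\]
By the claim, Lemma \ref{lem-gateway} and the triangle inequality, we have the following. If $y$ is long, then $(x,y)\in E$ if and only if
\begin{equation}\label{eq-one}
\dist(A_x,q_l(y))\leq(\ell(x)-i)+\lambda_l(y)+2i-s\quad\text{for some }l.
\end{equation}
If $x$ and $y$ are both long, then $(x,y)\in E$ if and only if
\begin{equation}\label{eq-two}
\dist(q_l(x),q_{l'}(y))\leq\lambda_l(x)+\lambda_{l'}(y)+2i-s\quad\text{for some }l,l'.
\end{equation}

Note that $2i-s\in\{0,-1\}$. So \eqref{eq-two} is a Boolean combination, of size bounded in terms of $N$, of conditions on one variable and conditions $\dist(q_l(x),q_{l'}(y))\leq m$ with $m\leq2N$. By Lemma \ref{lem-balls}(iii), its indicator has norm bounded in terms of $\calc$ and $N$.

If $y$ is long and $x$ is not, then $-\rho\leq\ell(x)-i<N+\rho$. The same reasoning applies to \eqref{eq-one}, using the bounds $b(m)$. The case where only $x$ is long is symmetric. If neither is long, then $\ell(x)+\ell(y)<s+2N+2\rho$. So $\theta_j(x,y)=0$, provided that we take $K_0=2N(r_1)+2\rho$. This proves (ii).

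For (iii), enlarge $C_1$ so that $2\ell(x)\geq j+C_1$ implies $\ell(x)\geq i+N(r_0)+\rho+3\delta+1$. For two such indices the condition $\ell(x)+\ell(y)\geq j$ is automatic, and we may repeat the argument with $r=r_0$. Then $\theta_j$ is the indicator of \eqref{eq-two} with $N=N(r_0)$. Its norm is bounded in terms of $\calc$ alone.
\end{proof}

\section{The inductive step}\label{sec-step}

In this section we prove Proposition \ref{prop-step}. Fix $i$ and $n$, and write $\bY=\bY_i$, $\Sigma=\Sigma_{i-1}$, $|\cdot|=|\cdot|_{i-1}$ and $B=\Sigma^n$. Paths in $G$ are taken in the Cayley graph of $\Sigma$.

\subsection{Large projections}
Fix an integer $L\geq\max\{c_1(n+1),4c\}$. For $x\in B$, put
\[
\bY(x)=\{Y\in\bY:d_Y(1,x)>L\}.
\]
By Lemma \ref{lem-edge}(i), a geodesic from $1$ to $x$ contains a $Y$-edge for each $Y\in\bY(x)$. So $\bY(x)$ has at most $n$ elements.

For distinct $V,Y\in\bY$, write $V<Y$ if $d_V(1,\partial Y)>c$. This is the usual time order \cite{MM00,BBF15}. It is a total order on $\bY(x)$, and it satisfies
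\begin{equation}\label{eq-order}
d_V(x,y)\leq2c\quad\text{if }Y\in\bY(x)\cap\bY(y)\text{ and }V<Y.
\end{equation}
Let us recall why. By (H2), $V<Y$ implies $d_Y(1,\partial V)\leq c$, so the relation is antisymmetric. If also $Y\in\bY(x)$, then $d_Y(x,\partial V)>c$, and hence $d_V(x,\partial Y)\leq c$. This gives \eqref{eq-order}. It also gives $d_V(1,\partial Y)>L-c$ when $V\in\bY(x)$. Two incomparable elements of $\bY(x)$ would contradict (H2) for $x$. Finally, if $U<V<Y$ in $\bY(x)$, then $d_V(\partial U,\partial Y)>L-2c$. So $d_U(\partial V,\partial Y)\leq c$, and $d_U(1,\partial Y)>L-2c>c$.

List $\bY(x)$ as $U_1(x)<U_2(x)<\cdots$. The \emph{pattern} of $(x,y)\in B\times B$ consists of the cardinalities of $\bY(x)$ and $\bY(y)$, together with the set of pairs $(l,l')$ for which $U_l(x)=U_{l'}(y)$. The pattern is a tame kernel.

\subsection{Non-annular domains}
Suppose that $Y_i$ is not an annulus. We first replace $\pi_Y$ by an equivariant projection to which Theorem \ref{thm-words} applies.

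Let $P$ be the stabilizer of $Y_i$ in $G$. For $Y\in\bY$, put $P_Y=\{u\in G:uY_i=Y\}$. Say that $Y$ is \emph{near} $x\in G$ if $P_Y$ meets $x\Sigma^{2n}$. If $x\in B$ and $Y\in\bY(x)$, then $P_Y$ meets $B$, so $Y$ is near every point of $B$.

Fix a vertex $a_0\in\pi_{Y_i}(1)$. For $Y$ near $x$, define
\[
A_Y(x)=\{ua_0:u\in P_Y\text{ minimizes }|u^{-1}x|\}\subset\calc(Y).
\]
Then $A_{vY}(vx)=vA_Y(x)$ for $v\in G$. A shortest path from $P_Y$ to $x$ has no $Y$-edge, since both ends of such an edge lie in $P_Y$. By Lemma \ref{lem-edge}(i), the set $A_Y(x)\cup\pi_Y(x)$ has diameter at most $\rho:=2\lceil c_1\rceil(2n+1)$.

\begin{lem}\label{lem-proj}
For each $m$, the set of pairs $((Y,q),y)$ such that $Y\in\bY$ is near $y\in G$, $q\in\calc(Y)$ and $\dist(q,A_Y(y))\leq m$ is tame.
\end{lem}

\begin{proof}
Write $(Y,q)=u(Y_i,a)$, with $u\in G$ and with $a$ in a finite set of representatives for the $P$-orbits of vertices. The set $Q=\{v\in P:\dist(a,va_0)\leq m\}$ is basic by Lemma \ref{lem-balls}(i). The condition in the statement says that $u^{-1}y$ lies in
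\[
Q\cup\bigcup_{r=1}^{2n}\big(Q\Sigma^r\setminus P\Sigma^{r-1}\big).
\]
This is a Boolean combination of basic sets, so Theorem \ref{thm-words} applies.
\end{proof}

Let $N(\cdot)$, $C_0$ and $K_0$ be the constants of Section \ref{sec-curve} for $\calc(Y_i)$ and $\rho$. Note that $C_0$ does not depend on $n$. Put $r=L+\rho$, and fix an integer
\[
K\geq\max\{K_0,\ 2L+2\rho,\ N(r)+\rho+r\}.
\]
For $x,y\in G$ with $|x^{-1}y|\leq2n$, define
\[
\psi_Y(x,y)=\big(\dist(A_Y(x),A_Y(y))-K\big)_+,\qquad\psi(x,y)=\sum_Y\psi_Y(x,y),
\]
where $Y\in\bY$ runs over the domains near both $x$ and $y$. The distance between $A_Y(x)$ and $A_Y(y)$ differs from $d_Y(x,y)$ by at most $2\rho$. So
\begin{equation}\label{eq-vanish}
\psi_Y(x,y)=0\quad\text{if }d_Y(x,y)\leq2L.
\end{equation}
Since $2L\geq c_1(2n+1)$, Lemma \ref{lem-edge}(i) shows that the sum is finite. It also shows that a domain with $d_Y(x,y)>2L$ is near both $x$ and $y$. Therefore
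\begin{equation}\label{eq-proper}
d_Y(x,y)\leq\psi(x,y)+K+2\rho\quad\text{for all }Y\in\bY.
\end{equation}
The kernel $\psi$ is invariant under left multiplication by $G$.

We now restrict $\psi$ to $B\times B$. Choose a vertex $o_Y\in\pi_Y(1)$ for each $Y\in\bY$. For $Y\in\bY(x)$, put $\ell_Y(x)=\dist(o_Y,A_Y(x))$, and let $\ell(x)=\sum_{Y\in\bY(x)}\ell_Y(x)$. Call $Y$ \emph{common} if $Y\in\bY(x)\cap\bY(y)$. For common $Y$, put $\kappa_Y(x,y)=\ell_Y(x)+\ell_Y(y)-\psi_Y(x,y)$. Finally, let
\[
\psi_0(x,y)=\ell(x)+\ell(y)-\sum_{Y\text{ common}}\kappa_Y(x,y).
\]

\begin{lem}\label{lem-error}
The kernel $e=\psi-\psi_0$ is tame on $B\times B$.
\end{lem}

\begin{proof}
By \eqref{eq-vanish}, only domains in $\bY(x)\cup\bY(y)$ contribute to $\psi$. Hence
\[
e(x,y)=\sum_{Y\in\bY(x)\setminus\bY(y)}\big(\psi_Y(x,y)-\ell_Y(x)\big)+\sum_{Y\in\bY(y)\setminus\bY(x)}\big(\psi_Y(x,y)-\ell_Y(y)\big).
\]
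By symmetry, it suffices to fix $l\leq n$ and to show that $\psi_Y(x,y)-\ell_Y(x)$ is tame on the tame set where $Y=U_l(x)\notin\bY(y)$. On this set we have $A_Y(y)\subset B(o_Y,r)$.

If $\ell_Y(x)<N(r)+\rho$, then $\psi_Y(x,y)=0$, and we are left with a finite-valued function of $x$. Otherwise, Lemma \ref{lem-gateway} applied to $o_Y$ and $A_Y(x)$ gives vertices $q_j(x)\in B(o_Y,N(r))$ such that
\begin{align*}
e'(x,y)&:=\dist(A_Y(x),A_Y(y))-\ell_Y(x)\\
&\phantom{:}=\min_j\Big(\big[\dist(A_Y(x),q_j(x))-\ell_Y(x)\big]+\dist(q_j(x),A_Y(y))\Big).
\end{align*}
The bracket is a finite-valued function of $x$. The last term is at most $N(r)+r$, so it is tame by Lemma \ref{lem-proj}. Hence $e'$ is tame. Since $e'\geq-r$, we have
\[
\psi_Y(x,y)-\ell_Y(x)=\max\big\{e'(x,y)-K,\ -\min\{\ell_Y(x),K+r\}\big\},
\]
which is tame.
\end{proof}

\begin{lem}\label{lem-power}
On $B\times B$ we have $\sup_{|\zeta|=t}\|\zeta^\psi\|<\infty$ for each $t\in(0,1)$, and
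\[
\limsup_{t\uparrow1}\|t^\psi\|\leq1+C_0.
\]
\end{lem}

\begin{proof}
For $Y\in\bY(x)$, let $s_Y(x)$ be the sum of $\ell_V(x)$ over all $V\in\bY(x)$ with $V\geq Y$. Suppose that $Y$ is common. If $V<Y$ is also common, then $\psi_V(x,y)=0$ by \eqref{eq-order} and \eqref{eq-vanish}. So
\[
\ell(x)+\ell(y)-\sum_{V<Y\text{ common}}\kappa_V=s_Y(x)+s_Y(y)+e_Y(x,y).
\]
Here $e_Y$ is the sum of $\ell_V(x)$ over $V\in\bY(x)\setminus\bY(y)$ with $V<Y$, plus the symmetric sum. By \eqref{eq-order}, each of these terms is at most $L+2c+\rho$. Thus, for each $l\leq n$, the kernel $e^{(l)}=e_{U_l(x)}$ is tame on the set where $U_l(x)$ is common. We extend it by zero.

For fixed $Y$, consider the family of sets $A_Y(x)$ with $x\in B$ and $Y\in\bY(x)$. By Lemma \ref{lem-proj}, Proposition \ref{prop-threshold} applies to this family, with base vertex $o_Y$ and with a constant $C_1$ independent of $Y$. Let $\theta_{Y,j}$ be the indicator of $\{\kappa_Y\geq j\}$.

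Fix $\zeta$ with $0<|\zeta|=t<1$, and a square root of $\zeta$. For an integer $\kappa\geq0$ we have $\zeta^{-\kappa}-1=(1-\zeta)\sum_{j=1}^\kappa\zeta^{-j}$. Telescoping over the common domains in increasing order gives
\begin{equation}\label{eq-tele}
\zeta^{\psi_0}=\zeta^{\ell(x)+\ell(y)}+\sum_{Y\text{ common}}\zeta^{e_Y}R_Y,
\end{equation}
where
\[
R_Y(x,y)=(1-\zeta)\sum_{j\geq1}\zeta^{s_Y(x)-j/2}\,\zeta^{s_Y(y)-j/2}\,\theta_{Y,j}(x,y).
\]

Let $Y\in\bY(x)$ and $j\geq1$. Call $(Y,j)$ \emph{regular} for $x$ if $j\leq2\ell_Y(x)-C_1$. Call it \emph{exceptional} for $x$ if $2\ell_Y(x)-C_1<j\leq2\ell_Y(x)+C_1$. By Proposition \ref{prop-threshold}(i), no other pairs contribute.

As $(Y,j)$ runs over the regular pairs for $x$, the integers $2s_Y(x)-j$ are distinct and non-negative. There are at most $2nC_1$ exceptional pairs, and they satisfy $2s_Y(x)-j\geq-C_1$. Hence
\[
\sum_{\text{regular}}t^{2s_Y(x)-j}\leq\frac1{1-t},\qquad
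\sum_{\text{exceptional}}t^{2s_Y(x)-j}\leq C_2:=2nC_1t^{-C_1}.
\]
Split $\sum_YR_Y$ into four parts, according to the type of $(Y,j)$ for $x$ and for $y$. Apply \eqref{eq-sum} to each part. We use Proposition \ref{prop-threshold}(iii) when both types are regular, and Proposition \ref{prop-threshold}(ii) otherwise. This gives
\begin{equation}\label{eq-R}
\Big\|\sum_{Y\text{ common}}R_Y\Big\|\leq|1-\zeta|\left(\frac{C_0}{1-t}+2C_1\sqrt{\frac{C_2}{1-t}}+C_1C_2\right).
\end{equation}
The same bound holds for the kernel $R^{(l)}$ which equals $R_{U_l(x)}$ when $U_l(x)$ is common and vanishes otherwise. By \eqref{eq-tele},
\[
\zeta^\psi=\zeta^e\Big(\zeta^{\ell(x)+\ell(y)}+\sum_{Y\text{ common}}R_Y+\sum_{l=1}^n\big(\zeta^{e^{(l)}}-1\big)R^{(l)}\Big).
\]
The first kernel in the parentheses has norm at most $1$, and $e$ and the $e^{(l)}$ are tame. This proves the first assertion. For $\zeta=t\uparrow1$, the right side of \eqref{eq-R} tends to $C_0$. The second assertion now follows from \eqref{eq-tame}.
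\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-step} for non-annular $Y_i$]
Choose $t<1$ so close to $1$ that $\|t^\psi\|\leq2+C_0$ on $B\times B$, and that $t^{\psi(1,x)}\geq1-\varepsilon$ for $x\in E$. Fix $t'\in(t,1)$. By Lemma \ref{lem-power} and Cauchy's formula on the circle $|\zeta|=t'$, the indicator of $\{\psi=m\}$ has norm $O(t'^{-m})$. Hence $t^\psi1_{\{\psi\leq M\}}\to t^\psi$ in norm as $M\to\infty$.

Define $\phi(x)=t^{\psi(1,x)}$ if $|x|\leq2n$ and $\psi(1,x)\leq M$, and $\phi(x)=0$ otherwise. By invariance of $\psi$, the kernel $\phi(x^{-1}y)$ equals $t^\psi1_{\{\psi\leq M\}}$ on $B\times B$. For large $M$ we get $\|\phi\|_B\leq3+C_0$ and $\phi\geq1-\varepsilon$ on $E$. The support of $\phi$ is bounded for $|\cdot|_i$, by \eqref{eq-proper} and Lemma \ref{lem-edge}(iii). So we can take $\Lambda_i=3+C_0$.
\end{proof}

\subsection{Annuli}
Suppose that $Y_i$ is an annulus. For $Y\in\bY$, the group $G\cap M(Y)$ is generated by $T_Y=D_Y^\omega$, where $\omega\geq1$ does not depend on $Y$. We have $T_{uY}=uT_Yu^{-1}$ for $u\in G$.

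Let $x,y\in G$, and let $m$ be an integer minimizing $|(T_Y^mx)^{-1}y|$. A geodesic from $T_Y^mx$ to $y$ has no $Y$-edge. Indeed, otherwise we could multiply the part before that edge by a power of $T_Y$ and collapse the edge, contradicting minimality. By Lemma \ref{lem-edge}(i) and (H5),
\begin{equation}\label{eq-twist}
d_Y(T_Y^mx,y)\leq c_1(|x^{-1}y|+1),\qquad\big|\,\omega|m|-d_Y(x,y)\big|\leq c_1(|x^{-1}y|+1)+c.
\end{equation}
In particular there are finitely many minimizers. Let $\tau_Y(x,y)$ be the least one. For $u\in G$ and $a,b\in\mathbb Z$, we have
\[
\tau_{uY}(ux,uy)=\tau_Y(x,y),\qquad\tau_Y(T_Y^ax,T_Y^by)=\tau_Y(x,y)+b-a.
\]

\begin{proof}[Proof of Proposition \ref{prop-step} for annular $Y_i$]
Fix an integer $K\geq2L+c_1(2n+1)+c$. For $\eta>0$, let $F_\eta(m)=(1-\eta|m|)_+$. This is a positive definite function on $\mathbb Z$. Put
\[
\phi_\eta(x)=\prod_{Y\in\bY}F_\eta\big((|\tau_Y(1,x)|-K)_+\big)\quad\text{if }|x|\leq2n,
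\]
and $\phi_\eta(x)=0$ otherwise. By \eqref{eq-twist}, a factor can differ from $1$ only if $d_Y(1,x)>2L$. By Lemma \ref{lem-edge}(i), this happens for at most $2n$ domains. So $\phi_\eta\to1$ on $E$ as $\eta\to0$. The support of $\phi_\eta$ is bounded for $|\cdot|_i$, by \eqref{eq-twist} and Lemma \ref{lem-edge}(iii). It remains to bound $\|\phi_\eta\|_B$.

For $x\in B$, put $a_Y(x)=\tau_Y(1,x)$ if $Y\in\bY(x)$, and $a_Y(x)=0$ otherwise. Let $x_Y=T_Y^{-a_Y(x)}x$. By minimality and \eqref{eq-twist}, we have $x_Y\in B$ and $d_Y(1,x_Y)\leq L$. For $x,y\in B$,
\[
\tau_Y(x,y)=a_Y(y)-a_Y(x)+\tau_Y(x_Y,y_Y).
\]
By \eqref{eq-twist}, every minimizer for the pair $(x_Y,y_Y)$ lies in $[-K,K]$. The kernel
\[
\varphi_\eta(x,y)=\prod_{Y\in\bY}F_\eta\big(a_Y(y)-a_Y(x)\big)
\]
is positive definite with diagonal $1$, so it has norm $1$. We show that $\phi_\eta(x^{-1}y)-\varphi_\eta(x,y)$ tends to $0$ in norm on $B\times B$.

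It suffices to do this on the set of pairs with a fixed pattern. In both products, the factors with $Y\notin\bY(x)\cup\bY(y)$ equal $1$. There remain at most $2n$ factors, indexed by $Y=U_l(x)$ or $Y=U_l(y)$.

Consider one of them. As the pattern is fixed, $a_Y(x)$ and $x_Y$ are functions of $x$, while $a_Y(y)$ and $y_Y$ are functions of $y$. The element $T_Y$ is a function of one of the two variables. The number $\tau_Y(x_Y,y_Y)$ is determined by the numbers
\[
\min\big\{|x_Y^{-1}T_Y^{-m}y_Y|,\ 2n+1\big\},\qquad|m|\leq K.
\]
These are tame by Theorem \ref{thm-words}. Hence $\tau_Y(x_Y,y_Y)$ is tame.

For $|m|\leq K$, the function
\[
a\longmapsto F_\eta\big((|a+m|-K)_+\big)-F_\eta(a)
\]
on $\mathbb Z$ is bounded by $2K\eta$ and vanishes for $|a|>\eta^{-1}+2K$. Its $\ell^2$-norm therefore tends to $0$ with $\eta$. By the remark after \eqref{eq-sum}, the difference between corresponding factors of the two products tends to $0$ in norm. The factors of $\varphi_\eta$ have bounded norm, and there are at most $2n$ of them. So the difference of the products also tends to $0$ in norm. Thus $\|\phi_\eta\|_B\leq2$ for small $\eta$, and we can take $\Lambda_i=2$.
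\end{proof}

This completes the proofs of Proposition \ref{prop-step} and Theorem \ref{main2}.

\section{Applications to $W^*$-superrigidity}\label{sec-w}

We use the notion of proper proximality only through the following two results.

\begin{theorem}[{\cite[Theorem 1.5 and Proposition 1.6]{BIP21}}]\label{thm-bip}
If a countable group $\Gamma$ is properly proximal and weakly amenable, then $\Gamma$ is $\calc$-rigid and $L\Gamma$ has no Cartan subalgebra. Finite direct products of properly proximal groups are properly proximal.
\end{theorem}

\begin{theorem}[{\cite[Theorem 7]{HHL20}}]\label{thm-hhl}
An infinite subgroup of $\Mod(S)$ is properly proximal if and only if its FC-center is finite. This is the case for every subgroup containing two independent pseudo-Anosov elements.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{main3}]
Let $\Gamma<\Mod(S)$ be infinite. If its FC-center is finite, then $\Gamma$ is $\calc$-rigid by Theorems \ref{main2}, \ref{thm-bip} and \ref{thm-hhl}.

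Suppose that the FC-center is infinite. We use a construction of Ozawa and Popa \cite{OP10b}. The FC-center is amenable, hence finitely generated and virtually abelian \cite{Iv92}. Its centralizer $\Gamma_0$ is therefore a normal subgroup of finite index in $\Gamma$. The center $A$ of $\Gamma_0$ is infinite and normal in $\Gamma$.

The group $\Gamma$ is finitely generated or not, but in any case it is countable and residually finite \cite[Chapter 6]{FM11}. Let $X$ be its completion along a decreasing sequence of finite index normal subgroups, contained in $\Gamma_0$ and with trivial intersection. The translation action $\Gamma\ca X$ is free, ergodic and p.m.p. Let $\bar A$ be the closure of $A$ in $X$. An element of $\Gamma\cap\bar A$ lies in $\Gamma_0$ and centralizes it, so $\Gamma\cap\bar A=A$.

Let $\mathcal B\subset L^\infty(X)\rtimes\Gamma$ be the abelian algebra generated by $L^\infty(X/\bar A)$ and the canonical unitaries $u_a$, $a\in A$. Since $\Gamma/A$ acts freely on $X/\bar A$, the relative commutant of $L^\infty(X/\bar A)$ is $L^\infty(X)\rtimes A$. An element of the latter algebra commutes with all $u_a$ only if its Fourier coefficients are $\bar A$-invariant. So $\mathcal B$ is maximal abelian.

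The algebra $\mathcal B$ is normalized by all $u_\gamma$, $\gamma\in\Gamma$. It is also normalized by every unitary $v\in L^\infty(X)$ satisfying $v(ax)=\chi(a)v(x)$ for $a\in\bar A$, where $\chi$ is a character of $\bar A$. Choosing a Borel section of $X\to X/\bar A$, we see that these unitaries generate $L^\infty(X)$. So $\mathcal B$ is a Cartan subalgebra. For every unitary $w$, we have $\|E_{L^\infty(X)}(wu_aw^*)\|_2\to0$ as $a\to\infty$ in $A$. Hence $\mathcal B$ is not unitarily conjugate to $L^\infty(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Each group in (i)--(iv) is an infinite normal subgroup of $\Mod(S)$, and so it contains two independent pseudo-Anosov elements \cite[Chapter 7]{Iv92}. By Theorems \ref{main2}, \ref{thm-bip} and \ref{thm-hhl}, any finite direct product $\Gamma$ of such groups is $\calc$-rigid.

Let $\Gamma\ca X$ and $\Lambda\ca Y$ be free, ergodic, p.m.p.\ actions, and suppose that $L^\infty(X)\rtimes\Gamma$ is isomorphic to an amplification of $L^\infty(Y)\rtimes\Lambda$. The corresponding amplification of $L^\infty(Y)$ is a Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$, so it is unitarily conjugate to $L^\infty(X)$. The two actions are therefore stably orbit equivalent \cite{Si55,FM77}.

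Every free, ergodic, p.m.p.\ action of a finite product of groups from (i) is stably $OE$-superrigid by \cite{Ki08}. The same holds for finite products of groups from (ii)--(iv) by \cite[Theorem 6.4 and Remark 6.8]{CK15}. Hence the two actions are stably conjugate.
\end{proof}

The other orbit equivalence results of \cite{CK15} transfer in the same way. An action is \emph{aperiodic} if every finite index subgroup acts ergodically.

\begin{cor}
Let $\Gamma$ be a finite direct product of groups from Theorem \ref{main1}{\rm(ii)--(iv)}, and let $\Gamma\ca X$ be a free, ergodic, p.m.p.\ action. Then $L^\infty(X)\rtimes\Gamma$ has trivial fundamental group. If the action is aperiodic, then every free, ergodic, p.m.p.\ action with an isomorphic crossed product is conjugate to it.
\end{cor}

\begin{proof}
By uniqueness of the Cartan subalgebra, both statements reduce to the corresponding statements about the orbit equivalence relation. These are \cite[Theorems 6.4 and 6.5, Remark 6.8]{CK15}.
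\end{proof}

Finally, Corollary \ref{main3} applies to subgroups that are not normal.

\begin{cor}
Every free, ergodic, p.m.p.\ action of the mapping class group of a handlebody of genus at least three is stably $W^*$-superrigid.
\end{cor}

\begin{proof}
This group embeds in the mapping class group of the boundary surface, and it is properly proximal \cite{HHL20}. So it is $\calc$-rigid by Theorems \ref{main2} and \ref{thm-bip}. Its free, ergodic, p.m.p.\ actions are stably $OE$-superrigid by a theorem of Hensel and Horbez \cite{HH21}. We conclude as in the proof of Theorem \ref{main1}.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[Be06]{Be06} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BHS17]{BHS17} J. Behrstock, M. Hagen and A. Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. 114 (2017).

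\bibitem[BKMM12]{BKMM12} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[BF08]{BF08} G. Bell and K. Fujiwara, \emph{The asymptotic dimension of a curve graph is finite}, J. Lond. Math. Soc. 77 (2008).

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015).

\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[Bo08]{Bo08} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

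\bibitem[CIK15]{CIK15} I. Chifan, A. Ioana and Y. Kida, \emph{$W^*$-superrigidity for arbitrary actions of central quotients of braid groups}, Math. Ann. 361 (2015).

\bibitem[CK15]{CK15} I. Chifan and Y. Kida, \emph{$OE$ and $W^*$ superrigidity results for actions by surface braid groups}, arXiv:1502.02391.

\bibitem[CH89]{CH89} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. 96 (1989).

\bibitem[DKN20]{DKN20} V. Disarlo, T. Koberda and J. de la Nuez Gonz\'alez, \emph{The model theory of the curve graph}, arXiv:2008.10490.

\bibitem[FM11]{FM11} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2011.

\bibitem[FM77]{FM77} J. Feldman and C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras, II}, Trans. Amer. Math. Soc. 234 (1977).

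\bibitem[GH10]{GH10} E. Guentner and N. Higson, \emph{Weak amenability of CAT(0)-cubical groups}, Geom. Dedicata 148 (2010).

\bibitem[GRT26]{GRT26} E. Guentner, E. Reckwerdt and R. Tessera, \emph{Proper actions and weak amenability of classical relatively hyperbolic groups}, Ann. Inst. Fourier 76 (2026).

\bibitem[HH21]{HH21} S. Hensel and C. Horbez, \emph{Measure equivalence rigidity of the handlebody groups}, arXiv:2111.10064.

\bibitem[HHL20]{HHL20} C. Horbez, J. Huang and J. L\'ecureux, \emph{Proper proximality in non-positive curvature}, arXiv:2005.08756.

\bibitem[HPV13]{HPV13} C. Houdayer, S. Popa and S. Vaes, \emph{A class of groups for which every action is $W^*$-superrigid}, Groups Geom. Dyn. 7 (2013).

\bibitem[Iv92]{Iv92} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem[Ki08]{Ki08} Y. Kida, \emph{Orbit equivalence rigidity for ergodic actions of the mapping class group}, Geom. Dedicata 131 (2008).

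\bibitem[Ki10]{Ki10} Y. Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. 171 (2010).

\bibitem[MM99]{MM99} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Oz08]{Oz08} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem[OP10a]{OP10a} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

\bibitem[OP10b]{OP10b} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra, II}, Amer. J. Math. 132 (2010).

\bibitem[PV14a]{PV14a} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014).

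\bibitem[PV14b]{PV14b} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem[Si55]{Si55} I. M. Singer, \emph{Automorphisms of finite factors}, Amer. J. Math. 77 (1955).

\end{thebibliography}

\end{document}
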